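\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bs}{\mathbf s}
\newcommand{\sD}{\mathscr D}
\newcommand{\sT}{\mathscr T}
\newcommand{\sK}{\mathscr K}
\newcommand{\sB}{\mathscr B}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\sR}{\mathscr R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\p}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\QDM}{QDM}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Quantum cohomology under smooth flips}
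\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\dashrightarrow X'$ be any flip of smooth projective varieties. We prove that, after a non-linear change of variables, the big quantum $D$-module of $X'$ is an orthogonal direct summand of that of $X$. This gives an embedding $QH(X')\hookrightarrow QH(X)$ of $F$-manifolds. The base points at which the natural summand has this form are characterized by a hard Lefschetz condition, which holds outside a hypersurface. For standard $(r,r')$ flips over a base $S$ the condition holds at the origin, and the complement consists of $r-r'$ copies of the quantum $D$-module of $S$. This proves a conjecture of Gu, Yu and Yu.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Quantum cohomology has no pull-back maps in general, and birational transformations are the first place to look for a substitute. Simple flops preserve the quantum ring up to analytic continuation \cite{LLW1}. Under a flip $X\dashrightarrow X'$ one expects the quantum ring of $X'$ to survive as a factor of that of $X$. Lee, Lin and Wang \cite[Theorem 0.1]{LLW} proved this for the toric local models of simple flips. Here we treat all flips of smooth projective varieties, with no assumption on the exceptional loci.

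\subsection{Quantum cohomology over a base}

Fix a complex projective variety $\bar X$. A \emph{variety over $\bar X$} is a connected smooth projective variety $V$ with a morphism $\psi:V\to\bar X$. Classes on $\bar X$ are pulled back without mention. Let $\{T_i\}$ be a homogeneous basis of $H(V)=H^*(V,\C)$ with $T_0=1$. Write $\bt=\sum t^iT_i$, where $t^i$ has the parity of $T_i$.

In the big quantum product $*$ we give a curve class $\beta$ the weight $q^\beta Q^{\psi_*\beta}$. Here $q^\beta$ depends on $\beta$ modulo torsion, and $Q$ is the Novikov variable of $\bar X$. We will specialize $q$ and keep $Q$ formal. Setting $Q=0$ retains only the curves contracted by $\psi$. For $\xi\in H^2(\bar X)$ put $\delta_\xi Q^{\bar\beta}=(\xi.\bar\beta)Q^{\bar\beta}$. The Dubrovin connection is
\[
\nabla_{t^i}=\p_i+z^{-1}T_i*,\qquad
\nabla_{\delta_\xi}=\delta_\xi+z^{-1}\xi*,\qquad
\nabla_{z\p_z}=z\p_z-z^{-1}E*+\mu,
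\]
where $E=c_1(V)+\sum(1-\frac12\deg T_i)t^iT_i$ and $\mu=\frac12(\deg-\dim V)$. The pairing $\int_Va(-z)a'(z)$ is flat.

Restrict the structure constants of $*$, and all their derivatives, to even $\bt$ with no $H^2$-component. By the dimension axiom their $Q$-coefficients are homogeneous series $\sum q^\beta p_\beta(\bt)$ with polynomial $p_\beta$. These series, the coordinates of such $\bt$, and all $q^\beta$ for $\beta\in H_2(V,\Z)$ generate an integral domain $R_V$. The even derivations $\p_i$ act on $R_V$, through the divisor axiom when $T_i\in H^2(V)$.

A \emph{point} is a $\C$-algebra map $b:R_V\to\Lambda$ to an algebraically closed field. Taylor expansion at $b$, in variables $\bs\in H(V)$, gives a connection
\[
\sD(V,b)\quad\text{on}\quad H(V)\otimes\Lambda\ps{\bs,Q,z}.
\]
No convergence is needed for this. We call $b$ \emph{generic} if it is injective. We call it \emph{admissible} if the Taylor map $R_V\to\Lambda\ps{\bs^\ev}$ is injective.

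Suppose that $-K_V$ is $\psi$-ample. Then each coefficient in $(Q,\bt)$ involves finitely many $\beta$, and $q^\beta\mapsto e^{\bt.\beta}$ embeds $R_V$ in $\C\ps{\bt^\ev}$. So the \emph{origin} $\bt=0$ is an admissible point over $\C$. For $v\in H^\ev(V)$, the point $\bt=\epsilon v$ is admissible over the algebraic closure of $\C(\!(\epsilon)\!)$.

Suppose instead that $K_V$ is $\psi$-ample. Then the structure constants are polynomial at each order in $Q$ (Lemma \ref{l:poly}). We may substitute a $\Lambda^\times$-valued character $c$ for $q$, and an even element $\sigma\in H(V)\otimes\Lambda\ps{\bs,Q}$ for $\bt$. The $H^2$-component of $\sigma$ is required to have no constant term. We denote the pulled-back connection by $\sD(V;c,\sigma)$.

\subsection{Statement of results}

Let $\psi:X\to\bar X$ and $\psi':X'\to\bar X$ be birational morphisms from smooth projective varieties, and assume that
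\[
K_{X'}\text{ is $\psi'$-ample.}
\]
This includes birational morphisms $X\to X'=\bar X$. It also includes all smooth \emph{flips}, where $\bar X$ is normal, $\psi$ and $\psi'$ are small, and $-K_X$ is $\psi$-ample. Let $U\subset\bar X$ be the open set over which both morphisms are isomorphisms, and let $\rho$ denote restriction to $H(U)$. Fix an ample divisor $A$ on $\bar X$ such that $A+K_{X'}$ is ample.

At a point $b$ of $X$, with $\bs=Q=0$, the quantum ring is a finite dimensional $\Lambda$-algebra. Let $P_b$ be its local factor containing the class of a point.

\begin{theorem}\label{t:main}
For an admissible point $b$ of $X$ the following are equivalent.
\begin{itemize}
\item[(L)] The nilpotent part of $(A-E)*$ on $P_b$ has the same Jordan type as the Lefschetz operator $(A+K_{X'})\cup$ on $H(X')$.
\item[(D)] There is an orthogonal decomposition $\sD(X,b)=\sT\oplus\sK$, with $\sT$ extending $P_b$, and an isomorphism $G:\sT\cong\sD(X';c,\sigma)$ of connections with pairing.
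\end{itemize}
Moreover:
\begin{itemize}
\item[(1)] There is a non-zero $\Delta\in R_X$ such that {\rm(L)} holds whenever $b(\Delta)\ne0$. For a flip, it holds at $\bt=\epsilon v$ for all $v$ in a dense Zariski open subset of $H^\ev(X)$.
\item[(2)] In {\rm(D)} one can arrange that
\begin{equation}\label{e:norm}
\rho\,G\equiv\rho\pmod Q,\qquad c(\gamma)=b(q^\gamma)\quad\text{for }\gamma\in H_2(U,\Z).
\end{equation}
For a flip, this identifies the Novikov variables through $H_2(X)=H_2(U)=H_2(X')$.
\item[(3)] Under {\rm(D)}, the map $\sigma$ has a section $\widehat\Psi$ over $\Lambda\ps Q$ which is an embedding of formal $F$-manifolds. Along it there is a ring decomposition
\[
Q_{\widehat\Psi}H(X)\cong QH(X')\times(\sK/z\sK).
\]
\end{itemize}
\end{theorem}

A flip is a \emph{standard $(r,r')$ flip} if it has the following form. There are vector bundles $F,F'$ of ranks $r+1>r'+1\ge2$ on a connected smooth subvariety $S\subset\bar X$, and $U=\bar X\setminus S$. The preimages of $S$ are $Z=P_S(F)\subset X$ and $Z'=P_S(F')\subset X'$, with normal bundles $F'(-1)$ and $F(-1)$. Finally $\mathrm{Bl}_ZX=\mathrm{Bl}_{Z'}X'$. The flip is \emph{simple} if $S$ is a point.

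Put $d=r-r'$, and let $\ell,\ell'$ be the contracted lines. Let $\Psi:H(X')\to H(X)$ be the correspondence given by the graph closure, and $\Phi$ its adjoint. For $V=X,X',S$ let $\QDM(V)$ be the Dubrovin connection in which $\beta$ has weight $Q^{\psi_*\beta}\kappa^{c_1(V).\beta}$. For $X$ this only adjoins a root $\kappa=(q^\ell)^{1/d}$ and its inverse to the Novikov ring. On $X'$ it gives $q^{\ell'}=1/q^\ell$.

\begin{theorem}\label{t:standard}
For every standard flip there are a homogeneous change of variables $(\sigma,\varsigma_1,\dots,\varsigma_d)$ with invertible Jacobian and a homogeneous isomorphism
\[
\QDM(X)\cong\sigma^*\QDM(X')\oplus\bigoplus_{j=1}^{d}\varsigma_j^*\QDM(S)
\]
over $\C[\kappa^{\pm1/2}]\ps{Q,\bt,z}$. It preserves the pairings, and the connections in all of $\bt,Q,\kappa,z$. In particular $QH(X)\cong QH(X')\times QH(S)^{r-r'}$.

At $Q=\bt=z=0$ and as $\kappa\to\infty$, we have $\sigma\to0$, and the inclusion of the first summand tends to $\Psi g$. Here $g$ is a graded isometry of $H(X')$ with $\rho g=\rho$. If $\dim S\le d$, in particular for simple flips, then $g=1$.
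\end{theorem}

The decomposition in Theorem \ref{t:standard} was conjectured by Gu, Yu and Yu \cite[Conjecture 1.8]{GYY}. They proved it for simple wall-crossings of GIT quotients, and hence for local models. Iritani treated toric flips \cite{Ir1} and blow-ups \cite{Ir2}. For global standard flips, Shen and Shoemaker \cite{SS} determined the spectrum of the extremal quantum product and its asymptotic classes. Theorem \ref{t:main} needs neither a GIT presentation nor a local model.

One question remains open. For a non-standard flip we do not know whether the origin itself always satisfies (L). Theorem \ref{t:main} reduces this to a computation with three-point invariants of contracted curves.

The proof has two parts. At a generic point we follow the summand containing the point class through a weak factorization, using the blow-up formula (\S\ref{s:generic}). The idea of following spectral summands through a factorization is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. We work relative to $\bar X$, where $X'$ contributes a single summand with polynomial structure constants. The main step is then to pass from the generic point to a given one (\S\ref{s:special}). For this we show that the hard Lefschetz property produces a rigid frame. In \S\ref{s:standard} we verify the required Jordan types at the origin of a standard flip.

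\section{Block-diagonalization over the base}

This section collects the formal properties of the connections that we will compare.

\subsection{Relatively ample canonical class}

\begin{lemma}\label{l:poly}
Suppose that $A+K_V$ is ample, and put $N=(A+K_V)\cup$.
\begin{itemize}
\item[(1)] Each $Q$-coefficient of a structure constant is a polynomial in the $q^\beta e^{\bt.\beta}$ and the $t^i$ with $\deg T_i\ne2$.
\item[(2)] Modulo $Q$ and the odd variables, the quantum corrections to $T_i*$ raise degrees by more than $T_i\cup$ does. In particular $(A-E)*=-t^0+N+N_{\ge2}$, where $N_{\ge2}$ raises $\mu$ by at least $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a non-zero term of a structure constant, of class $\beta$ with $\psi_*\beta=\bar\beta$. It has at most $b_1(V)$ variables dual to $H^1(V)$. If it has $k$ variables dual to $H^{\ge3}(V)$, then
\[
k/2-\mathrm{const}\le c_1(V).\beta\le A.\bar\beta,
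\]
by the dimension axiom and by ampleness. Hence $k$ and $(A+K_V).\beta$ are bounded, which proves (1). Part (2) follows from the dimension axiom, since a non-zero contracted class has $K_V.\beta>0$.
\end{proof}

\subsection{Blocks}

Let $\sO=\Lambda\ps{\bs,Q}$, with finitely many even and odd variables $\bs$. A \emph{connection} over $\sO$ is a finite free $\Z/2$-graded $\sO\ps z$-module with two further structures. The first is a flat $\nabla$ along $\p_{s^i}$, $\delta_\xi$, $z\p_z$ such that $z\nabla$ preserves the module. The second is a flat perfect pairing, sesquilinear in $z$. Isomorphisms preserve all these data. The \emph{closed fiber} is the reduction modulo $(\bs,Q,z)$. When $K_V$ is $\psi$-ample, a connection is \emph{of type $V$} if it is isomorphic to some $\sD(V;c,\sigma)$.

Connections can be pulled back by substitutions $\bs=\bs(\tilde\bs,Q)$ without constant term. We call such a substitution a \emph{submersion} if its Jacobian at the closed point is surjective. It then has a section. So a connection is of type $V$ if and only if its pull-back by a submersion is.

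The next lemma is the classical block-diagonalization; compare \cite[\S3]{LLW} and \cite{HYZZ}.

\begin{lemma}\label{l:block}
Decompose the closed fiber into joint generalized eigenspaces of the even operators $z\nabla_{s^i}$. This lifts uniquely to a $\nabla$-stable decomposition of the connection, and the lift is orthogonal.
\end{lemma}

\begin{proof}
Choose a constant even vector field $v$ separating the joint eigenvalues. The eigenspaces lift modulo $z$ by Hensel's lemma. The commutator with $z\nabla_v$, taken modulo $z$, is invertible on off-diagonal matrices. So $z\nabla_v$ can be block-diagonalized order by order in $z$. For the same reason, an off-diagonal $\sO\ps z$-linear map commuting with $z\nabla_v$ is zero. By flatness this applies to the off-diagonal parts of the other operators and of the pairing. It also applies to the comparison of two lifts.
\end{proof}

We call the summands \emph{blocks}. They are compatible with submersions and with extensions of $\Lambda$. The closed fibers of the blocks of $\sD(V,b)$ are the local factors of the quantum ring. If $K_V$ is $\psi$-ample there is only one block, by Lemma \ref{l:poly}(2).

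Modulo $Q$, the divisor axiom gives $z\nabla_{\delta_A}=A\cup$. If $\psi$ is birational and $n=\dim\bar X$, then $(A\cup)^n$ has rank one, with image spanned by the point class. Thus there is exactly one block on which $(z\nabla_{\delta_A})^n\not\equiv0\pmod Q$. We call it the \emph{principal block}. For $V=X$ its closed fiber is $P_b$. An isomorphism from a principal block to $\sD(X';c,\sigma)$ is \emph{normalized} if it satisfies \eqref{e:norm}.

\subsection{Change of the ground field}

\begin{lemma}\label{l:descent}
A connection over $\Lambda\ps{\bs,Q}$ which is of type $V$ after an extension of $\Lambda$ is of type $V$ over $\Lambda$. The same holds for the existence of a normalized isomorphism.
\end{lemma}

\begin{proof}
Take as unknowns the values of $c$ and the Taylor coefficients of $\sigma$, $G$ and $G^{-1}$. By Lemma \ref{l:poly}(1) the conditions are polynomial equations over $\Lambda$ in countably many unknowns. A proper ideal of such equations has a zero in $\Lambda$, because $\Lambda$ is uncountable and algebraically closed.
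\end{proof}

Two generic points of $V$ become equal in a common extension field. We may therefore speak of the \emph{generic blocks} of $V$ and of their types.

Put $\sO_0=\Lambda\ps{\bs^\ev}$, and let $\Omega$ be an algebraic closure of its fraction field. \emph{Re-expansion} is the map
\[
\theta:\Lambda\ps{\bs,Q}\to\Omega\ps{\bs',Q},\qquad u(\bs,Q)\mapsto u(\bs^\ev+\bs',Q).
\]
If $b$ is admissible, then $\theta^*\sD(V,b)$ is the connection at a generic point, namely the Taylor map of $b$. Each block of $\sD(V,b)$ then re-expands to a sum of generic blocks.

We also need a standard fact of differential algebra.

\begin{lemma}\label{l:const}
Let $\mathscr F$ be a field with derivations, $k$ its field of constants, and $B$ a $k$-algebra. Every differential ideal of $\mathscr F\otimes_kB$ is generated by its intersection with $B$.
\end{lemma}

\begin{proof}
We may assume that the intersection is zero. If the ideal is not zero, take in it a non-zero $\sum u_i\otimes b_i$ of minimal length, with $u_1=1$. Its derivatives are shorter, so they vanish. Hence it lies in $B$, a contradiction.
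\end{proof}

\section{From blow-ups to the generic decomposition}\label{s:generic}

In this section we identify the generic principal block of $X$. For standard flips we identify the other generic blocks too.

\subsection{Blow-ups and projective bundles}

We use the following two results. Here $q$ is the Novikov variable of $V$, and $\sR=\C[\fq^{\pm1/m}]\ps{q,\tilde\bt}$ for a suitable $m$, with $\fq$ of positive degree.

\begin{theorem}[{\cite[Theorem 5.18]{Ir2}, \cite[\S2]{Ir3}; \cite[Theorems 1.7, 5.1]{IK}}]\label{t:iritani}
\leavevmode
\begin{itemize}
\item[(a)] Let $\varphi:\tilde V\to V$ be the blow-up of a smooth center $W$ of codimension $k\ge2$, with exceptional divisor $D$. Send the Novikov variables of $\tilde V$ and $W$ to $q^{\varphi_*\beta}\fq^{-D.\beta}$ and $q^\beta\fq^{-c_1(N_{W/V}).\beta/(k-1)}$. Then the quantum $D$-module of $\tilde V$ is the direct sum of the pull-back of that of $V$ by a map $\tau(\tilde\bt)$ and the pull-backs of that of $W$ by $k-1$ maps $\varsigma_j(\tilde\bt)$. At $q=\tilde\bt=0$ we have $\tau=O(\fq^{-1})$, and the projection to the first summand is $\varphi_*+O(\fq^{-1})$.
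\item[(b)] Let $\varphi:\tilde V=P_V(F)\to V$, where $F$ has rank $k\ge2$ and is twisted so that $F^\vee$ is globally generated. Send the Novikov variables of $\tilde V$ and $V$ to $q^{\varphi_*\beta}\fq^{\mathcal O(1).\beta}$ and $q^\beta\fq^{-c_1(F).\beta/k}$. Then the quantum $D$-module of $\tilde V$ is the direct sum of $k$ pull-backs of that of $V$.
\end{itemize}
In both cases the change of variables is homogeneous over $\sR$ and has invertible Jacobian. The isomorphism is homogeneous over $\sR\ps z$. It preserves parities, pairings, and the connections in $\tilde\bt,q,\fq,z$.
\end{theorem}

\begin{lemma}\label{l:blowup}
Let $V$ be a variety over $\bar X$. In case {\rm(a)}, the generic blocks of $\tilde V$ are the pull-backs by submersions of the generic blocks of $V$ and of $k-1$ copies of $W$. In case {\rm(b)}, they are such pull-backs from $k$ copies of $V$.
\end{lemma}

\begin{proof}
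Let $\sR_0$ be the domain obtained from $\sR$ by killing the odd variables and the torsion of curve classes. Let $\Lambda$ be an algebraic closure of its fraction field. Apply to Theorem \ref{t:iritani} the substitution
\[
\sR\to\Lambda\ps{\tilde\bs,Q},\qquad q^\beta\mapsto q^\beta Q^{\psi_*\beta},\quad\tilde\bt\mapsto\tilde\bt^\ev+\tilde\bs .
\]
The module of $\tilde V$ becomes $\sD(\tilde V,\tilde b)$. The point $\tilde b$ is generic, because distinct curve classes of $\tilde V$ go to distinct monomials.

Consider a summand, pulled back from $V_1=V$ or $W$ by a map $\varsigma$. Let $\varsigma_0$ be the value of $\varsigma$ at $\tilde\bs=Q=0$. By Taylor's formula the summand is the pull-back of $\sD(V_1,b_1)$ by $\bs=\varsigma-\varsigma_0$. Here $b_1$ sends $q^\beta$ to its prescribed monomial times $e^{\varsigma_0.\beta}$, and sends $t^i$ to $\varsigma_0^i$. These substitutions are jointly invertible. So each is a submersion, and the identity directions separate the summands.

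It remains to see that $b_1$ is injective. Let $\sum q^\beta p_\beta$ be a non-zero element of $R_{V_1}$, and order its terms by an ample class of $V$. The leading part of its image is a non-zero finite combination of the functions $e^{\bar\varsigma.\beta}p_\beta(\bar\varsigma)$, where $\bar\varsigma=\varsigma_0|_{q=0}$ and the coefficients are monomials in $q,\fq$. Up to constants, the components of $\bar\varsigma$ are part of a formal coordinate system over $\C(\fq^{1/m})$. These exponential polynomials are therefore linearly independent.
\end{proof}

\subsection{Restriction to the common open set}

Suppose that $V\to\bar X$ is an isomorphism over $U$. Contracted curves miss $U$, so
\begin{equation}\label{e:rho}
\rho(a*a')\equiv\rho(a)\cup\rho(a')\pmod Q.
\end{equation}

\begin{lemma}\label{l:U}
In case {\rm(a)} assume that $W\cap U=\emptyset$, and let $\iota$ be the inclusion of the first summand. Then $\rho\iota\equiv\rho$ and $\rho(\tau)\equiv\rho(\tilde\bt)$ modulo the non-contracted curve classes.
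\end{lemma}

\begin{proof}
Work modulo these classes. We compare $M_1=\rho\iota$ with $M_2=e^{\rho(\tau-\tilde\bt)/z}\rho$. By homogeneity, their coefficients in $(q,\tilde\bt)$ are Laurent series in $\fq^{-1/m}$ over $\C[z^{\pm1}]$. Let $\omega$ be ample on $V$. Let $(v,\xi)$ be one of $(\fq\p_\fq,0)$, $(\p_{\tilde t^i},0)$, $(\omega q\p_q,\omega)$. By \eqref{e:rho} and $\rho(D)=0$, both maps satisfy
\[
z\,v(M)+\rho(\xi+v\tilde\bt)\,M=M\circ(\xi+v\tau)* .
\]

The map $\iota$ is adjoint to the projection. So at $q=\tilde\bt=0$ both $M_1$ and $M_2$ are $\rho+O(\fq^{-1})$. There the equation for $\fq\p_\fq$ has coefficient $O(\fq^{-1})$, which forces $M_1=M_2$. The equations in $\tilde\bt$ extend this equality to the locus $q=0$. A lowest term $q^\beta M_\beta$ of $M_1-M_2$ would then satisfy
\[
z(\omega.\beta)M_\beta+\rho(\omega)M_\beta-M_\beta\,\omega=0,
\]
so it vanishes by nilpotence. Thus $M_1=M_2$. Since $M_1$ has no pole in $z$, neither has $M_2(1)$. This gives $\rho(\tau)=\rho(\tilde\bt)$, and then $M_1=\rho$.
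\end{proof}

\subsection{Weak factorization}

\begin{proposition}\label{p:generic}
The generic principal block of $X$ is of type $X'$, by a normalized isomorphism. For a standard flip, all other generic blocks of $X$ are of type $S$.
\end{proposition}

\begin{proof}
By \cite[Theorem 0.1.1]{AKMW}, $X$ and $X'$ are joined by blow-ups and blow-downs along smooth irreducible centers disjoint from $U$. Every intermediate variety has a projective morphism to $X$ or to $X'$. So the whole chain consists of varieties over $\bar X$.

The first assertion is tautological for $X'$. Consider one step $\tilde V\to V$ with center $W$. Since $A^n$ vanishes on $W$, Lemma \ref{l:blowup} identifies the principal block of $\tilde V$ with a pull-back of that of $V$. By Lemma \ref{l:U} this identification commutes with $\rho$ modulo $Q$, and the two generic points agree on $q^\gamma$ for $\gamma\in H_2(U,\Z)$. Pulling back by the submersion, or by a section of it, carries a normalized isomorphism from either variety to the other. Lemma \ref{l:descent} lets us change the generic point between steps. This proves the first assertion.

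For a standard flip put $Y=\mathrm{Bl}_ZX=\mathrm{Bl}_{Z'}X'$. Apply Lemma \ref{l:blowup} to $Y\to X'$ and then to $Z'\to S$. It shows that every non-principal generic block of $Y$ is of type $S$; note that $K_S$ is relatively ample because $S\subset\bar X$. Applied to $Y\to X$, the lemma shows that the non-principal generic blocks of $X$ pull back to such blocks.
\end{proof}

\section{Existence of $\widehat\Psi$ as an $F$-embedding}\label{s:special}

The isomorphisms of Proposition \ref{p:generic} are defined over very large fields and cannot be evaluated at a given point. We now show that one rank condition is enough to specialize them.

\subsection{Lefschetz frames and specialization}

On the reduction modulo $Q$ of any connection, define
\[
\Theta=z\nabla_{z\p_z}+z\nabla_{\delta_A}.
\]
For the Dubrovin connection this is $z^2\p_z+(A-E)*+z\mu$. Let $\Theta_0$ be the operator induced on the closed fiber.

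\begin{proposition}\label{p:special}
Let $A+K_V$ be ample and $N=(A+K_V)\cup$. Let $\sB$ be a connection over $\Lambda\ps{\bs,Q}$ such that $\theta^*\sB$ is of type $V$. Then $\Theta_0$ has a single eigenvalue $\lambda$, and $\sB$ is of type $V$ if and only if
\begin{equation}\label{e:rank}
\rk(\Theta_0-\lambda)^j\ge\rk N^j\qquad\text{for all }j\ge1 .
\end{equation}
In that case equality holds. If $\sB$ is the principal block of $X$ at an admissible point, $V=X'$, and the isomorphism for $\theta^*\sB$ is normalized, then so can be the one for $\sB$.
\end{proposition}

\begin{proof}
Write $H=H(V)$. Let $\fg=\bigoplus_{j\in\Z}\fg_j$ be the even endomorphisms of $H$, graded by $\ad\mu$. By hard Lefschetz,
\begin{equation}\label{e:HL}
\ad N:\fg_j\to\fg_{j+1}\text{ is injective for }j<0\text{ and surjective for }j\ge0 .
\end{equation}
So every element of $N+\fg_{\ge2}$ is conjugate to $N$ by an element of $1+\fg_{>0}$. With Lemma \ref{l:poly}(2), this proves that \eqref{e:rank} is necessary.

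Fix $G:\theta^*\sB\cong\sD(V;c,\sigma)$. In Steps 1 and 2 we work modulo $Q$ and the odd variables, that is, over $\sO_0\ps z$. The existence of $G$ shows that $\Theta$ modulo $z$ is a scalar in $\sO_0$ plus a nilpotent operator whose generic Jordan type is that of $N$. We subtract this scalar from $\Theta$, and the corresponding scalar on the side of $V$.

Now assume \eqref{e:rank}. By semicontinuity, all powers of the nilpotent operator have constant rank on each parity. Hence it has a Jordan basis over $\sO_0$, and we may write
\[
\Theta=z^2\p_z+N+z\mu+\sum_{k\ge1}z^kB_k,\qquad B_k\in\fg\otimes\sO_0 .
\]

\smallskip\noindent
\emph{Step 1: there is a frame in which $\Theta=z^2\p_z+N'+z\mu$, with $N'\in N+\fg_{\ge2}\otimes\sO_0$.}
We call such a frame a \emph{Lefschetz frame}. The first half of the construction follows the pattern of Drinfeld--Sokolov reduction \cite{DS}.

Set $\bs'=0$, and conjugate the operator of $V$ into the form $z^2\p_z+N+z\mu+zB$ with $B\in\fg_{>0}\otimes\Omega$. In this frame write $G=\sum z^kG_k$. Then $[N,G_0]=0$, so $G_0^{\pm1}\in\fg_{\ge0}$. For $k\ge1$,
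\[
[N,G_k]+(k-1+\ad\mu)G_{k-1}+BG_{k-1}=\sum_{j=1}^kG_{k-j}B_j .
\]
Suppose that $B_j\in\fg_{>1-j}$ and $G_j\in\fg_{>-j}$ for $1\le j<k$. The equation then gives
\begin{equation}\label{e:DS}
G_0B_k\equiv[N,G_k]\pmod{\fg_{>1-k}} .
\end{equation}
Hence $B_k$ lies in the constant subspace $[N,\fg]+\fg_{>1-k}$. This holds over $\Omega$, and therefore over $\sO_0$. A gauge transformation $1+z^kY$ over $\sO_0$ now puts $B_k$ in $\fg_{>1-k}$, without changing lower orders. After this change, \eqref{e:DS} and \eqref{e:HL} give $G_k\in\fg_{>-k}$. By induction, and passing to the $z$-adic limit, we obtain $B_k\in\fg_{>1-k}$ for all $k$.

Give $z^k\fg_j$ the weight $k+j$. Every $z^kB_k$ now has weight greater than $1$. A term $z^kY$ of weight $w>1$, with $k\ge1$, is removed by the gauge transformation $1-z^{k-1}Y/(w-1)$. This creates a multiple of $z^{k-1}[N,Y]$, which has the same weight, and terms of higher weight. We proceed by induction on $w$ and descending induction on $k$. Since $j$ is bounded, the process converges $z$-adically to a Lefschetz frame.

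\smallskip\noindent
\emph{Step 2: the frame can be chosen so that $G$ is constant.}
Restore the variables $\bs'^{\,\ev}$. Both $\theta^*\sB$ and $\sD(V;c,\sigma)$ now have Lefschetz frames, with operators $N'$ and $N''$. In these frames
\begin{equation}\label{e:rigid}
N''G_{k+1}-G_{k+1}N'+(k+\ad\mu)G_k=0\qquad(k\ge0).
\end{equation}
Write $G_k^{(j)}$ for the component in $\fg_j$. Let $j$ be the least degree occurring in any $G_k$. The degree $j$ part of \eqref{e:rigid} is $(k+j)G_k^{(j)}=0$. If $j<0$, then degree $j$ occurs only for $k=-j$. The degree $j+1$ part of the equation with index $k-1$ then reads $[N,G_k^{(j)}]=0$, contrary to \eqref{e:HL}. So all $G_k$ lie in $\fg_{\ge0}$. Next let $j\ge0$ be the least degree occurring in a $G_k$ with $k\ge1$. Again $(k+j)G_k^{(j)}=0$, which is impossible. Thus $G$ is independent of $z$.

It follows that on $\sB$ we have $z\nabla_{s^i}=z(\p_i+\Gamma_i)+C_i$ for even $s^i$, where $\Gamma_i,C_i$ are matrices over $\sO_0$ and $\theta(\Gamma_i)=G^{-1}\p_iG$. The connection $\p_i+\Gamma_i$ is flat, so a change of frame over $\sO_0$ makes $\Gamma_i=0$. Then $G$ is a constant matrix $g$ over $\Omega$.

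\smallskip\noindent
\emph{Step 3: extension to $Q$ and the odd variables.}
This is an extension of framing as in \cite{HYZZ}. Consider the derivation $\nu=\delta_A+\sum_{\odd}s^i\p_{s^i}$. It grades the monomials in $(Q,\bs^\odd)$ by non-negative integers, and only $1$ has degree $0$. Lift the frame of Step 2 arbitrarily, and write $z\nabla_\nu=z\nu+\sum_{k\ge0}M_k$ according to this grading. Here $M_0=g^{-1}(A\cup)g$ is nilpotent and independent of $z$.

Under a gauge transformation $P=1+\sum_{k\ge1}P_k$, the term $M_k$ changes by $kzP_k+[M_0,P_k]$ plus terms involving only $P_1,\dots,P_{k-1}$. Write $P_k=\sum_lz^lP_{k,l}$. Asking that the new $M_k$ be independent of $z$ amounts to prescribing
\[
kP_{k,l}+[M_0,P_{k,l+1}]\qquad\text{for all }l\ge0 .
\]
Since $\ad M_0$ is nilpotent, there is exactly one solution. So there is a unique lift of the frame in which the matrix of $z\nabla_\nu$ is independent of $z$.

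The matrix of $z\nabla_\nu$ on $\sD(V;c,\sigma)$ is $(A+\nu\sigma)*$, which is also independent of $z$. The same uniqueness, applied over $\Omega$, shows that $G=g$ identically.

\smallskip\noindent
\emph{Step 4: the change of variables.}
Put $\sA_0=\Omega\otimes_\Lambda\sO_0$ and $\sA=(\Omega\otimes_\Lambda\Lambda\ps\bs)\ps Q$. We regard $\sA$ as a subring of $\Omega\ps{\bs,Q}$, with $\Omega$ as constants. Extend $\theta$ to $\sA$ by $\Omega$-linearity. This extension is injective. Indeed, its kernel on $\sA_0$ generates a proper differential ideal of $\Omega\otimes_\Lambda\operatorname{Frac}\sO_0$, and that ideal is zero by Lemma \ref{l:const}.

Change the frame by $g$. The matrices of the connection and pairing of $\sB$ now have entries in $\sA\ps z$, and $\theta$ carries them to those of $\sD(V;c,\sigma)$. In particular $\theta(z\nabla_{s^i}1)=\p_i\sigma$. Integrating, we get $\sigma=\theta(\sigma_1)$ for some $\sigma_1\in H\otimes\sA$. Let $\eta\in H^2(V)\otimes\sA_0$ be the $H^2$-component of $\sigma_1$ modulo $(Q,\bs^\odd)$.

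Let $\sA_0[y]$ be the group ring of $H_2(V,\Z)/\mathrm{torsion}$, with derivations $\p_iy^\beta=(\p_i\eta.\beta)y^\beta$. Form the Dubrovin connection of $V$ at $\sigma_1$, writing $y^\beta$ in place of $q^\beta e^{\eta.\beta}$. By Lemma \ref{l:poly}(1), its equality with $\sB$ is expressed by the vanishing of a family of elements of $\sA_0[y]$. These elements lie in the kernel $\mathfrak p$ of the map
\[
\sA_0[y]\to\Omega\ps{\bs'^{\,\ev}},\qquad y^\beta\mapsto c(\beta)e^{\theta(\eta).\beta},
\]
which extends $\theta$. The ideal $\mathfrak p$ is differential and $\mathfrak p\cap\sA_0=0$. It therefore generates a proper differential ideal of $\mathscr F[y]$, where $\mathscr F=\operatorname{Frac}\Omega\ps{\bs^\ev}$.

The elements $w^\beta=y^\beta e^{-(\eta-\eta(0)).\beta}$ are constants, and $\mathscr F[y]=\mathscr F\otimes_\Omega\Omega[w]$. By Lemma \ref{l:const}, our ideal is generated by a proper ideal of $\Omega[w]$. A zero of the latter is a character $c'$, and
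\[
\sB\cong\sD\bigl(V;c',\sigma_1-\eta(0)\bigr)\qquad\text{over }\Omega\ps{\bs,Q}.
\]
By Lemma \ref{l:descent}, $\sB$ is of type $V$ over $\Lambda$.

Finally suppose that $G$ is normalized. The congruence $\rho g\equiv\rho$ persists because $\theta$ is injective. By \eqref{e:rho}, compatibility with $z\nabla_{s^i}$ gives $\rho(\p_i\sigma)\equiv\rho(T_i)$. Hence $y^\gamma-b(q^\gamma)e^{\bs.\gamma}\in\mathfrak p$ for $\gamma\in H_2(U,\Z)$. Evaluating the new solution at $\bs=0$ gives $c'(\gamma)=b(q^\gamma)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $\sT$ be the principal block of $\sD(X,b)$ and $\sK$ the sum of the others. Assume (L). Then $\rk\sT=\dim H(X')$. The re-expansion $\theta^*\sT$ contains the generic principal block, which has the same rank by Proposition \ref{p:generic}. So the two are equal, and Proposition \ref{p:special} gives (D) together with (2). Conversely, (D) implies (L) by Lemma \ref{l:poly}(2) and \eqref{e:HL}.

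For (1), note that the point class is a multiple of $A^n$, so at $Q=0$ it is killed by $T_i*$ whenever $\deg T_i>0$. Thus $P_b$ is the common kernel of high powers of the even $T_i*$ with $i\ne0$. Consequently (L) is a statement about the ranks of finitely many matrices over $R_X$. It holds at a generic point, by Proposition \ref{p:generic}. Hence it holds wherever a suitable product $\Delta$ of minors is non-zero. For a flip, $\Delta$ is a non-zero element of $\C\ps{\bt^\ev}$. Then $\Delta(\epsilon v)\ne0$ whenever its lowest homogeneous part does not vanish at $v$.

For (3), identify vector fields over $\Lambda\ps Q$ with $H(X)\otimes\sO$. Then $\sT/z$ and $\sK/z$ are complementary ideals. A vector field $v$ lies in $\sT/z$ exactly when $\nabla_v$ preserves $\sK$. By flatness, $\sT/z$ is closed under brackets. Let $\mathcal M$ be its leaf through $\bs=0$.

Modulo $z$ we have $G(v*w)=d\sigma(v)*G(w)$ for $w\in\sT/z$. Let $e$ be the identity of $\sT/z$. Then $G(e)$ generates the quantum ring of $X'$, so it is invertible. Therefore $d\sigma(v)=G(v)*G(e)^{-1}$ on $\sT/z$, and this map is a ring isomorphism. Thus $\sigma$ maps $\mathcal M$ isomorphically onto the formal neighborhood of $\sigma|_{\bs=0}$, preserving products. Its inverse is $\widehat\Psi$. \qed

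\section{Exact determination for standard flips}\label{s:standard}

We now verify \eqref{e:rank} for every block at the origin, and deduce Theorem \ref{t:standard}. The spectrum found below agrees with that of \cite{SS}. The additional information we need is the Jordan type.

\subsection{Classical cohomology and the extremal product}

Let $i:Z\to X$ and $\pi:Z\to S$ be the natural maps, and let $h=c_1(\mathcal O_Z(1))$. Note that $n=\dim S+r+r'+1$ and $c_1(X).\ell=d$. Put
\[
k_j(\gamma)=i_*(h^j\pi^*\gamma),\qquad\mathsf K_j=k_j(H(S)),\qquad\Pi=i_*\pi^*\pi_*i^* .
\]
Write $L=(A+K_X)\cup$ and $N=(A+K_{X'})\cup$. The additive decomposition below is well known; we include a proof for completeness.

\begin{lemma}\label{l:classical}
\leavevmode
\begin{itemize}
\item[(1)] $\Phi\Psi=1$ and $\Phi L\Psi=N$.
\item[(2)] $H(X)=\Psi H(X')\oplus\mathsf K_0\oplus\dots\oplus\mathsf K_{d-1}$, and $\Phi$ kills the $\mathsf K_j$. The pairing $(k_j\gamma,k_l\gamma')$ is zero for $j+l<d-1$, and is $(-1)^{r'+1}\int_S\gamma\gamma'$ for $j+l=d-1$.
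\item[(3)] At the origin, $\Theta_0=L-d\,\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
The composites in (1) are algebraic correspondences of dimensions $n$ and $n-1$. They are supported on $X'\times_{\bar X}X'$, which is the union of the diagonal and $Z'\times_SZ'$. They agree with $1$ and $N$ away from $Z'\times_SZ'$. That locus has dimension $n-1-d<n-1$, so they agree everywhere.

Likewise $\Phi k_j$ is a correspondence of dimension $\dim S+r-j$ supported on $S\times_{\bar X}X'=Z'$. It therefore vanishes for $j<d$. The pairings equal $\int_Zh^{j+l}c_{r'+1}(N_{Z/X})\pi^*(\gamma\gamma')$, which gives the stated values. Hence the sum in (2) is direct. Computing $\dim H(\mathrm{Bl}_ZX)$ from both sides shows that it is all of $H(X)$.

For (3), the two-point virtual class in degree $k\ell$ has dimension $n-1+kd$. It evaluates into $Z\times_SZ$, which has dimension $n-1+d$. So only $k=1$ contributes. Lines are unobstructed, and a unique line joins two distinct points of a fiber. The contribution is thus $[Z\times_SZ]$, which acts as $\Pi$. Now apply the divisor axiom.
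\end{proof}

\subsection{Shearing}

For $\kappa>0$ consider
\begin{equation}\label{e:scale}
\Theta_\kappa:=L-d\kappa^d\,\Pi=\kappa\cdot\kappa^{-\mu}\Theta_0\kappa^{\mu}.
\end{equation}
Following the shearing in \cite[\S3]{LLW}, we use the coordinates
\[
H(X')\oplus H(S)^d\to H(X),\qquad(a,\gamma_0,\dots,\gamma_{d-1})\mapsto\Psi a+\sum_j\kappa^{-j}k_j(\gamma_j).
\]

By Lemma \ref{l:classical}(2), $\Pi$ kills $\Psi H(X')$ and the $\mathsf K_j$ with $j<d-1$, while $\Pi k_{d-1}=(-1)^{r'+1}k_0$. On $Z$ we have $A+K_X=-dh+\pi^*\alpha$ for some $\alpha\in H^2(S)$. Hence
\[
Lk_j(\gamma)=-d\,k_{j+1}(\gamma)+k_j(\alpha\gamma).
\]
It follows that $L\Psi H(X')$ is orthogonal to $\mathsf K_j$ for $j<d-1$, so it lies in $\Psi H(X')\oplus\mathsf K_0$. In the sheared coordinates we obtain
\begin{equation}\label{e:shear}
\Theta_\kappa=\begin{bmatrix}N&O(1)\\O(1)&\kappa C+O(1)\end{bmatrix}\qquad(\kappa\to\infty),
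\end{equation}
where $C(\gamma_0,\dots,\gamma_{d-1})=-d\,((-1)^{r'+1}\gamma_{d-1},\gamma_0,\dots,\gamma_{d-2})$.

\begin{lemma}\label{l:jordan}
The eigenvalues of $\Theta_0$ are $0$, with multiplicity $\dim H(X')$, and the $d$ numbers $-d\omega$ with $\omega^d=(-1)^{r'+1}$, each with multiplicity $\dim H(S)$. If $A$ is replaced by a large multiple, then \eqref{e:rank} holds on the first generalized eigenspace with $V=X'$, and on the others with $V=S$.
\end{lemma}

\begin{proof}
By \eqref{e:scale}, $\Theta_\kappa/\kappa$ is conjugate to $\Theta_0$. By \eqref{e:shear}, it equals $(0\oplus C)+O(\kappa^{-1})$. This gives the eigenvalues. It also shows that the generalized eigenspaces tend to the eigenspaces of $0\oplus C$, with error $O(\kappa^{-1})$.

So the generalized kernel of $\Theta_\kappa$ is the graph of a map $H(X')\to H(S)^d$ of size $O(\kappa^{-1})$. On this graph $\Theta_\kappa$ acts as $N+O(\kappa^{-1})$. The ranks of its powers are independent of $\kappa$, and they can only drop in the limit. This proves \eqref{e:rank} for $X'$.

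The operator $A\cup$ commutes with $\Theta_\kappa$. In the sheared coordinates it acts as $A|_S$ on each copy of $H(S)$. The same limit argument shows that on the generalized eigenspace for $-d\omega$, the powers of $A$ have at least the ranks of the powers of $A|_S$ on $H(S)$. Replacing $A$ by $mA$ does not change this eigenspace, and turns $\Theta_0+d\omega$ into $mA$ plus a fixed operator. For large $m$ its powers have at least the ranks of those of $A$. Finally, all ample classes on $S$ have the same Jordan type, by hard Lefschetz.
\end{proof}

\subsection{Proof of Theorem \ref{t:standard}}

Let $o$ be the origin. Group the blocks of $\sD(X,o)$ according to the eigenvalue of $\Theta_0$. The group with eigenvalue $0$ contains the principal block and has rank $\dim H(X')$. Each other group has rank $\dim H(S)$. By Proposition \ref{p:generic}, each group therefore re-expands to a single generic block, of type $X'$ or $S$ respectively. Lemma \ref{l:jordan} and Proposition \ref{p:special} now give, over $\C\ps{\bt,Q,z}$,
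\begin{equation}\label{e:one}
\sD(X,o)\cong\sD(X';1,\sigma)\oplus\bigoplus_{j=1}^d\sD(S;c_j,\varsigma_j).
\end{equation}
The first character is trivial by \eqref{e:norm}. We absorb $c_j$ into a constant $H^2$-component of $\varsigma_j$. Apply the proof of Theorem \ref{t:main}(3) to each summand. It shows that the differential of $(\sigma,\varsigma_1,\dots,\varsigma_d)$ is a ring isomorphism, and in particular is invertible.

Next we restore the extremal variable. Comparing the exact sequences of the pairs $(X,Z)$ and $(\bar X,S)$ shows that the kernel of $\psi_*$ on $H_2(X,\Z)$ is $\Z\ell$. So $Q$ and $\kappa$ together record all curve classes of $X$, as claimed in the introduction. Give $\kappa$ and $z$ degree $1$, $Q$ degree $0$, and $t^i$ degree $1-\frac12\deg T_i$. Each of $\sigma$, $\varsigma_j$ extends uniquely from $\kappa=1$ to a series with the homogeneity of $\bt$. The isomorphism \eqref{e:one} extends uniquely to one commuting with
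\[
\mathrm{Gr}=z\p_z+\kappa\p_\kappa+\sum_i(1-\tfrac12\deg T_i)\,t^i\p_i+\mu .
\]
Only powers of $\kappa^{1/2}$ occur. By the dimension axiom all connection matrices are homogeneous. So compatibility with the pairings, and with $\nabla$ in $\bt,Q,z$, passes from $\kappa=1$ to all $\kappa$. On every summand we have
\[
\mathrm{Gr}=\nabla_{z\p_z}+\nabla_{\kappa\p_\kappa}+\sum_i(1-\tfrac12\deg T_i)\,t^i\nabla_{t^i},
\]
which gives compatibility with $\nabla_{\kappa\p_\kappa}$.

It remains to find the classical limit. Set $Q=\bt=z=0$, and let $\iota$ be the inclusion of the first summand. By \eqref{e:norm} and \eqref{e:rho}, the Euler fields of $X$ and $X'$ have the same restriction to $U$. Hence $\sigma$ has no $H^0$-component. It has no $H^2$-component by convention, so $\sigma=O(\kappa^{-1})$ by homogeneity.

The image of $\iota$ is the generalized kernel of $\Theta_\kappa$. By Lemma \ref{l:poly}(2) and the proof of Lemma \ref{l:jordan}, $\Phi\iota$ intertwines two operators of the form $N+O(\kappa^{-1})$. By homogeneity, $\Phi\iota=\sum_j\kappa^{-j}g_j$ with $g_j\in\fg_j$. The leading coefficient commutes with $N$, so by \eqref{e:HL} only $j\ge0$ occurs. The components of $\iota$ in the $\mathsf K_j$ are therefore $O(\kappa^{-1})$, and $\iota\to\Psi g$ with $g=g_0$. This $g$ is a graded isometry, and $\rho g=\rho$ by \eqref{e:norm}.

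Since $Z'$ has codimension $r+1$, the map $\rho$ is injective on $H^k(X')$ for $k\le2r+1$. If $\dim S\le d$, then $n\le2r+1$. So $g=1$ in degrees at most $n$, and hence in all degrees by Poincar\'e duality. \qed

\end{document}
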